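\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Convergence of a Ricci flat end toward a unique cylinder
and the converse of the Lagrange--Dirichlet theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study complete Ricci flat manifolds with linear volume growth. We show
that if one limit at infinity is a smooth cylinder, then the metric converges
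to that cylinder at a polynomial rate. No integrability or stability is
assumed. Integrability is replaced by a vector field which we attach to an
arbitrary real analytic function. The same vector field solves a problem of
Lyapunov and Arnold: an equilibrium of a mechanical system with analytic
potential is unstable if it is not a local minimum of the potential.
\end{abstract}

\section{Introduction}

For a metric $dt^2+g_t$ on $I\times N$, the tangential part of the equation
$\ric=0$ reads
$$\frac{\partial^2}{\partial t^2}g_t=2\ric(g_t)+\text{terms quadratic in }
\frac{\partial}{\partial t}g_t.$$
To leading order this is Newton's equation, with Perelman's functional
$\lambda$ as the potential. It is the second order counterpart of the Ricci
flow, which is the gradient flow of the same functional.

For either equation one would like to know whether a solution that converges
along one sequence of times has a unique limit. For the Ricci flow near a
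closed soliton, Sesum \cite{sesum} proved this when the soliton is
integrable, and Sun and Wang \cite{sunwang} removed that hypothesis. For
Ricci flat manifolds with Euclidean volume growth, the corresponding theorems
are due to Cheeger and Tian \cite{ct} and to Colding and Minicozzi \cite{cm}.
In both cases integrability was replaced by a \L ojasiewicz inequality, as in
Simon's work \cite{simon}. This method needs dissipation, which on a cone
comes from the growth of the cross sections. On a cylinder the cross sections
do not grow, and Newton's equation has no friction in the limit. Our first
theorem settles the question in this case.

\begin{theorem}\label{thm-ricci}
Let $(M^{n+1},g)$ be a complete connected Ricci flat manifold with
$\liminf_{R\to\infty}\vol(B_R(o))/R<\infty$. Assume that for some points
$p_i\to\infty$ the manifolds $(M,g,p_i)$ converge smoothly to
$(\R\times N,dt^2+\bar g)$, with $N$ closed. Then either $M$ is this
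cylinder, or the complement of a compact set in $M$ is diffeomorphic to
$(1,\infty)\times N$ in such a way that
$$|\nabla^k(g-dt^2-\bar g)|\le C_kt^{-\kappa}$$
for some $\kappa>0$ and all $k$. In particular, the limit at infinity is
unique.
\end{theorem}

The closest earlier results are those of Yan and Zhu. In \cite{yz1} they
proved uniqueness under integrability and stability assumptions on $\bar g$.
In \cite{yz2} they assumed instead that $M$ carries a harmonic function
asymptotic to a Busemann function. Theorem \ref{thm-ricci} needs none of
these assumptions.

The lack of friction is a difficulty already in finite dimensions. By the
Lagrange--Dirichlet theorem, a strict local minimum of the potential is a
stable equilibrium. The converse fails for smooth potentials \cite{painleve}.
Whether a critical point of an analytic potential is unstable when it is not
a minimum is a question that goes back to Lyapunov \cite{lyapunov}. For
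isolated critical points it is Arnold's Problem 1971-4 \cite{arnold}. The
tool that we build for Theorem \ref{thm-ricci} answers it.

\begin{theorem}\label{thm-ld}
Consider the Hamiltonian $\frac12\langle G(x)p,p\rangle+V(x)$ for $x$ near
$0\in\R^n$, where $G$ is a positive definite symmetric matrix of class $C^2$
and $V$ is real analytic. There is a neighborhood $U$ of $0$ such that no
motion with energy less than $V(0)$ stays in $U$ for all positive times. In
particular, if $0$ is a critical point of $V$ and is not a local minimum, then
the equilibrium $(0,0)$ is Lyapunov unstable.
\end{theorem}

This was known for two degrees of freedom \cite{pal77,taliaferro} and under
various conditions on the first terms of the Taylor series of $V$
\cite{lyapunov,chetaev,kozlov}. Palamodov \cite{pal95,pal20} proposed a proof
of the general case, using Euler type vector fields on a resolution of
singularities. As far as we know, that argument has not been accepted as
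complete, and later work such as \cite{bp} treats the problem as open. The
plan of finding a vector field which increases $|V|$ and whose symmetrized
derivative is bounded below belongs to Chetaev, Kozlov and Palamodov. Our
contribution is the construction of such a field, which rests on the
Lipschitz stratifications of Mostowski and Parusi\'nski. We do not treat
local minima that are not strict.

\medskip
\noindent{\it Outline of the proof of Theorem \ref{thm-ricci}}
\medskip

We follow the scheme of \cite{sesum}, which builds on \cite{simon} and
\cite{ct}. The convergence along one sequence gives a gauge on tubes of any
prescribed length. Here the gauge is a foliation by hypersurfaces of constant
mean curvature. The second fundamental form of the leaves solves an almost
linear equation, whose linear model has three kinds of modes:
\begin{itemize}
\item modes that grow exponentially,
\item modes that decay exponentially,
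\item finitely many modes that oscillate or change slowly.
\end{itemize}
A compactness argument shows that the first two kinds are negligible in a
suitable average. In \cite{sesum} the slow modes are removed by moving the
reference metric inside a smooth moduli space. For us the moduli space may be
singular, and the remaining modes move in an analytic potential $f$. We pair
their momentum with a vector field that is almost monotone and satisfies
$v(f)\approx f\log(1/|f|)$. The resulting inequality bounds the total
distance travelled by the cross section, and so the gauge extends to
infinity.

Section 2 collects the results that we quote. In section 3 we construct the
vector field and prove Theorem \ref{thm-ld}. Section 4 contains the proof of
Theorem \ref{thm-ricci}.

\section{Background}

We write $\ell(s)=\log(1/s)$, with the convention $0\cdot\ell(0)=0$. The
function $s\ell(s)$ increases on $[0,1/e]$ and is bounded on $[0,1]$. The
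letter $C$ and the symbol $O(\cdot)$ stand for uniform constants.

\begin{theorem}[Mostowski \cite{mostowski}, Parusi\'nski \cite{par}]
\label{thm-strat}
Let $B\subset\R^m$ be a closed ball centered at $0$, and let
$Y_1,\dots,Y_k\subset B$ be compact subanalytic sets. There are compact
subanalytic sets $0\in X^0\subset X^1\subset\dots\subset X^m=B$ and a
constant $C$ with the following properties.
\begin{enumerate}
\item $X^j\setminus X^{j-1}$ is empty or is a $j$-dimensional submanifold.
Its components are called strata, and each $Y_i$ is a union of strata.
\item Let $T_x$ be the tangent space at $x$ to the stratum through $x$. Call
a vector field $\xi$ on $B$ {\bf stratified} if $\xi(x)\in T_x$ for all $x$.
If $j\ge1$, $q\in X^j\setminus X^{j-1}$ and $e\in T_q$, there is a stratified
field with $\xi(q)=e$ and $\Lip\xi\le C|e|/\dist(q,X^{j-1})$.
\end{enumerate}
\end{theorem}

This is the existence theorem for Lipschitz stratifications
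\cite[section 1]{par}. Item 2 is their extension property for Lipschitz
stratified fields, applied to the field on $X^{j-1}\cup\{q\}$ that vanishes
on $X^{j-1}$ and equals $e$ at $q$.

\begin{theorem}[Hironaka; see {\cite[Theorem 0.1 and section 4]{bm}}]
\label{thm-res}
Let $Z\subset\R^k$ be compact and subanalytic, and let finitely many analytic
functions on $\R^k$ be given. Then $Z$ is the image of a compact analytic
manifold under an analytic map $\pi$ with the following property. Each point
of the manifold is the center of a chart $z$ in which the pullback of each
given function is either identically zero or a monomial $z^a$ times a nowhere
vanishing analytic function.
\end{theorem}

For a metric $g$ on a closed manifold $N$, let $\av$ denote the average over
$(N,g)$. Perelman's functional $\lambda(g)$ \cite{perelman} is the lowest
eigenvalue of $-4\Delta+\scal$. If $e^{-u/2}$ is the $L^2$-normalized first
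eigenfunction, then
\begin{equation}\label{eq-dlambda}
d\lambda_g(k)=-\int_N\langle\ric+\nabla^2u,k\rangle e^{-u}\,dV_g.
\end{equation}
The functional $\lambda$ is analytic on $C^{2,1/2}$ metrics, and its gradient
is an analytic map into $C^{0,1/2}$. At a Ricci flat metric the Lichnerowicz
Laplacian $\Delta_L$ preserves divergence free tensors, and on them the
second variation of $\lambda$ is $\frac12\av\langle\Delta_Lk,k\rangle$. See
\cite{chi,hm}.

We also use the splitting theorem for Ricci flat manifolds \cite{cg} and for
their Gromov--Hausdorff limits \cite{cc1}. Finally, if Ricci flat manifolds
converge in the pointed Gromov--Hausdorff sense to a smooth manifold of the
same dimension, then they converge smoothly \cite{anderson,cc2}.

\section{A vector field attached to an analytic function}

\subsection{The construction of the field}

Fix a stratification as in Theorem \ref{thm-strat}, with $B$ of radius at
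most $1/10$. Let $r_j(x)=\dist(x,X^j)$, and choose a nearest point
$b_j(x)\in X^j$. Near the origin, $r_0(x)=|x|$. Let $P_x$ be the orthogonal
projection onto $T_x$ and let $Q_x=\Id-P_x$.

If $\xi$ is as in item 2 of Theorem \ref{thm-strat}, then
$Q_xe=Q_x(\xi(q)-\xi(x))$. Hence for $q\in X^j\setminus X^{j-1}$ and every
$x$,
\begin{equation}\label{eq-w}
\|P_qQ_x\|=\|Q_xP_q\|\le C\frac{|x-q|}{r_{j-1}(q)}.
\end{equation}
Since $P_p-P_q=P_pQ_q-Q_pP_q$, it follows that
\begin{equation}\label{eq-w2}
\|Q_p-Q_q\|\le C\frac{|p-q|}{r_{j-1}(q)}
\qquad\text{if } p\in X^j,\ |p-q|\le\tfrac12r_{j-1}(q).
\end{equation}

We first construct the field on finite sets.

\begin{lemma}\label{lem-finite}
There is a constant $K$ such that every set $F\subset B$ of at most $m+2$
points carries vectors $w(x)\in T_x$, $x\in F$, with
\begin{equation}\label{eq-adm}
\bigl|w(x)-w(y)-\ell(|x-y|)(x-y)\bigr|\le K|x-y|\qquad(x,y\in F).
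\end{equation}
\end{lemma}

\begin{proof}
Let $F=\{x_1,\dots,x_s\}$ with $x_i\in X^{j_i}\setminus X^{j_i-1}$. There are
finitely many choices of $(j_1,\dots,j_s)$, so we may fix one. Apply Theorem
\ref{thm-res} to $Z=X^{j_1}\times\dots\times X^{j_s}$ and to the coordinates
of all the differences $x_i-x_{i'}$. Cover the resulting manifold by finitely
many of its charts, shrunk so that $|z|\le1/2$ and so that the nonvanishing
factors, their inverses and their derivatives are bounded.

Choose a preimage $z$ of $(x_1,\dots,x_s)$, and in a chart containing it put
$$\zeta=\sum_kz_k\,\ell(|z_k|)\frac{\partial}{\partial z_k},\qquad
(w(x_1),\dots,w(x_s))=d\pi_z(\zeta).$$
Near $(x_1,\dots,x_s)$ the set $Z$ is a product of strata, so
$w(x_i)\in T_{x_i}$. Let $y=x_i-x_{i'}$, and let $y^\nu$ be one of its
coordinates. If $y^\nu(z)\neq0$ and $y^\nu$ is $z^a$ times a nonvanishing
factor, then
$$\zeta(y^\nu)=y^\nu\Bigl(\sum_ka_k\ell(|z_k|)+O(1)\Bigr)
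=y^\nu\ell(|y^\nu|)+O(|y^\nu|).$$
If $y^\nu(z)=0$, then $\zeta(y^\nu)=0$. Since
$y^\nu\log(|y|/|y^\nu|)=O(|y|)$, we obtain (\ref{eq-adm}).
\end{proof}

We fix $K$ and call such a $w$ {\bf admissible}. No field satisfies
(\ref{eq-adm}) on an open set. The field that we construct next expands only
in the directions normal to the nearby strata, and Lemma \ref{lem-finite}
serves to show that its local pieces fit together.

\begin{proposition}\label{prop-field}
There is a vector field $v$ near $0\in\R^m$ such that
\begin{enumerate}
\item $v(x)\in T_x$ and $|v(x)-v(y)|\le C|x-y|\,\ell(|x-y|)$;
\item $\langle v(x)-v(y),x-y\rangle\ge-C|x-y|^2$;
\item each $x\in X^{m-1}$ lies in a set $F(x)$ of at most $m+1$ points such
that, for every admissible $w$ on $F(x)$, we have $v(x)=w(x)+\xi(x)$ for some
stratified $\xi$ with $\Lip\xi\le C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\sigma_j=\log(r_{j-1}/r_j)\ge0$. We construct fields
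$v_0,\dots,v_{m-1}$, shrinking the neighborhood of $0$ at each stage, with
the following properties.
\begin{itemize}
\item[$(A_d)$] $v_d(x)\in T_x$ for $x\in X^d$, and
$|v_d(x)-v_d(y)|\le C|x-y|\ell(|x-y|)$ for all $x,y$.
\item[$(B_d)$] Off $X^d$ the field $v_d$ is smooth, and
$$Dv_d(x)=\ell(r_d(x))\,\Id-\sum_{j=1}^d\sigma_j(x)P_{b_j(x)}+O(1).$$
\item[$(C_d)$] Each $x$ lies in a set $F_d(x)$ of at most $d+2$ points such
that, for every admissible $w$ on $F_d(x)$, there is a stratified $\xi$ with
$\Lip\xi\le C$ and $v_d(x)=w(x)+\xi(x)+O(r_d(x))$.
\end{itemize}
For $d=0$ take $v_0(x)=\ell(|x|)x$ and $F_0(x)=\{0,x\}$. Property $(C_0)$
holds because $w(0)\in T_0=\{0\}$.

Suppose that $u=v_{d-1}$ has been constructed, and write $R=r_{d-1}$ and
$r=r_d$. We will set $v_d=u+c$, where
$$c(q)=-Q_qu(q)\qquad\text{for }q\in X^d.$$
Since $w(q)$ and $\xi(q)$ lie in $T_q$, property $(C_{d-1})$ gives
\begin{equation}\label{eq-c0}
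|c(q)|\le CR(q).
\end{equation}

\medskip\noindent{\bf Step 1.} {\it If $q\in X^d\setminus X^{d-1}$ and
$|x-q|\le R(q)/2$, then both $Q_qDu(x)$ and $Du(x)Q_q$ equal
$\ell(R(q))Q_q+O(1)$.}
\medskip

By $(B_{d-1})$ it is enough to bound $\sigma_j(x)\|Q_qP_b\|$ for $j\le d-1$
and $b=b_j(x)$. This is clear if $\sigma_j(x)\le\log2$. Otherwise
$r_{j-1}(b)\ge r_{j-1}(x)/2$, while $|q-b|\le R(x)+r_j(x)\le2r_j(x)$. Then
(\ref{eq-w}) gives $\|Q_qP_b\|\le Ce^{-\sigma_j(x)}$, which suffices.

\medskip\noindent{\bf Step 2.} {\it If $p,q\in X^d$ and
$0<|p-q|\le R(q)/2$, then}
\begin{equation}\label{eq-c1}
c(p)-c(q)=\log\frac{R(q)}{|p-q|}\,Q_q(p-q)+O(|p-q|).
\end{equation}

We have
$$c(p)-c(q)=(Q_q-Q_p)u(p)-Q_q(u(p)-u(q)).$$
By Step 1, $Q_q(u(p)-u(q))=\ell(R(q))Q_q(p-q)+O(|p-q|)$. For the first term,
choose an admissible $w$ on $F_{d-1}(p)\cup\{q\}$, and write
$u(p)=w(p)+\xi(p)+e$ with $|e|\le CR(q)$. Since $w$ and $\xi$ are tangent to
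the strata at both $p$ and $q$,
$$(Q_q-Q_p)u(p)=Q_q(w(p)-w(q))+Q_q(\xi(p)-\xi(q))+(Q_q-Q_p)e.$$
By (\ref{eq-adm}) and (\ref{eq-w2}) this equals
$\ell(|p-q|)Q_q(p-q)+O(|p-q|)$, and (\ref{eq-c1}) follows.

\medskip\noindent{\bf Step 3.} {\it The extension of $c$, and $(A_d)$,
$(B_d)$.}
\medskip

For $q\in X^d$ and $s>0$ consider the affine map
$$c_{q,s}(x)=c(q)+\log^+\frac{R(q)}{s}\,Q_q(x-q).$$
Let $p,q\in X^d$ lie within $O(s)$ of $x$, and let $s'$ be comparable to $s$.
We claim that
\begin{equation}\label{eq-compat}
c_{p,s'}(x)-c_{q,s}(x)=O(s),\qquad Dc_{p,s'}-Dc_{q,s}=O(1).
\end{equation}
If $R(q)=O(s)$ this follows from (\ref{eq-c0}). So assume that
$\sigma=\log(R(q)/s)$ is large. The two logarithms differ by $O(1)$, and
$\sigma\|Q_p-Q_q\|\le C\sigma e^{-\sigma}\le C$ by (\ref{eq-w2}). This gives
the second estimate. Together with Step 2 it also gives
\begin{align*}
c_{p,s'}(x)-c_{q,s}(x)&=c(p)-c(q)-\sigma Q_q(p-q)+O(s)\\
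&=\log\frac{s}{|p-q|}\,Q_q(p-q)+O(s)=O(s).
\end{align*}

Take a Whitney partition of unity $\{\chi_i\}$ on the complement of $X^d$.
The supports have bounded overlap. The support of $\chi_i$ has diameter $s_i$
comparable to its distance from $X^d$, and $|\nabla\chi_i|\le C/s_i$. Let
$q_i\in X^d$ be a point nearest to this support, and define
$c=\sum\chi_ic_{q_i,s_i}$ off $X^d$. With $b=b_d(x)$, (\ref{eq-compat})
yields
\begin{equation}\label{eq-c2}
c(x)=c_{b,r(x)}(x)+O(r(x)),\qquad Dc(x)=\sigma_d(x)Q_b+O(1).
\end{equation}
Here we used $\log^+(R(b)/r(x))=\sigma_d(x)+O(1)$, which holds because
$|R(b)-R(x)|\le r(x)\le R(x)$. Since $\ell(R)+\sigma_d=\ell(r)$, we get
$(B_d)$.

On $X^d$ we have $v_d(q)=P_qu(q)\in T_q$. The bound
$|c(x)-c(y)|\le C|x-y|\ell(|x-y|)$ holds for $x,y\in X^d$ by (\ref{eq-c0})
and (\ref{eq-c1}). If $|x-y|\le\frac12\max(r(x),r(y))$, it follows from the
formula for $Dc$. In the remaining case $r(x)$ and $r(y)$ are at most
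$2|x-y|$, and we pass to $b_d(x)$ and $b_d(y)$ by the first formula in
(\ref{eq-c2}). This proves $(A_d)$.

\medskip\noindent{\bf Step 4.} {\it Property $(C_d)$.}
\medskip

Let $b=b_d(x)$. If $r(x)\ge R(b)/2$, then $R(x)\le3r(x)$ and $c(x)=O(r(x))$,
so we can take $F_d(x)=F_{d-1}(x)$.

Otherwise let $F_d(x)=F_{d-1}(b)\cup\{x\}$, and let $w$ be admissible on this
set. Write $u(b)=w(b)+\xi_1(b)+e$ with $|e|\le CR(b)$. By Theorem
\ref{thm-strat}, $P_be=\xi_2(b)$ for a stratified $\xi_2$ with
$\Lip\xi_2\le C$. With $\xi=\xi_1+\xi_2$ we have
$$v_d(b)=P_bu(b)=w(b)+\xi(b).$$
Since $b$ is a nearest point, $x-b=Q_b(x-b)$. Step 1 and (\ref{eq-c2}) now
give
\begin{align*}
v_d(x)-v_d(b)&=\Bigl(\ell(R(b))+\log\frac{R(b)}{r(x)}\Bigr)(x-b)+O(r(x))\\
&=\ell(|x-b|)(x-b)+O(r(x))=w(x)-w(b)+O(r(x)).
\end{align*}
As $\xi(x)-\xi(b)=O(r(x))$, this is $(C_d)$.

\medskip
Let $v=v_{m-1}$. Items 1 and 3 follow from $(A_{m-1})$ and $(C_{m-1})$. Off
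$X^{m-1}$ we can rewrite $(B_{m-1})$ as
$$Dv=\ell(r_0)\,\Id+\sum_{j=1}^{m-1}\sigma_jQ_{b_j}+O(1).$$
All terms but the last are nonnegative symmetric matrices. So item 2 holds
whenever the segment from $x$ to $y$ meets $X^{m-1}$ in finitely many points.
Such pairs are dense, since $X^{m-1}$ is compact, subanalytic and of
dimension less than $m$. By continuity item 2 holds for all pairs.
\end{proof}

\subsection{The virial inequality}

The next proposition is the form in which we use the field. The parameter
$\rho$ makes it small, and the parameter $\tau$ makes it smooth.

\begin{proposition}\label{prop-virial}
Let $f$ be real analytic near $0\in\R^n$, with $f(0)=0$. There are a
neighborhood of $0$ and constants $C,\rho_0>0$ such that for
$0<\tau\le\rho\le\rho_0$ there is a vector field $v=v_{\rho,\tau}$ on this
neighborhood, smooth in $(x,\tau)$, with
\begin{gather}
|v|\le C\rho\,\ell(\rho),\qquad |Dv|+|\partial_\tau v|\le C\ell(\tau),\qquad
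\langle Dv\,e,e\rangle\ge-C\ell(\rho)|e|^2,\label{eq-v1}\\
\bigl|\langle v,\nabla f\rangle-f\ell(|f|)\bigr|
\le C\ell(\rho)|f|+C\tau\ell(\tau).\label{eq-v2}
\end{gather}
\end{proposition}

\begin{proof}
Stratify a small ball in $\R^{n+1}$ so that $\R^n=\R^n\times\{0\}$ and the
graph of $f$ meet it in unions of strata. Both lie in $X^n$. Let $v$ be the
field of Proposition \ref{prop-field}. It is tangent to $\R^n$, as is every
stratified field.

For $x\in\R^n$ put $\hat x=(x,f(x))$ and $\nu=(-\nabla f(x),1)$. If
$a\in T_x$ and $\hat a\in T_{\hat x}$, then $a$ is horizontal and
$\hat a\perp\nu$. Hence
$\langle a,\nabla f(x)\rangle=\langle\nu,\hat a-a\rangle$. Since
$\hat x-x=(0,f(x))$, every stratified $\xi$ satisfies
\begin{equation}\label{eq-xif}
|\langle\xi,\nabla f\rangle|\le C(\Lip\xi)|f|.
\end{equation}
In the same way, an admissible $w$ on $F(x)\cup\{\hat x\}$ satisfies
$\langle w(x),\nabla f\rangle=f\ell(|f|)+O(|f|)$. Item 3 of Proposition
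\ref{prop-field} now gives
\begin{equation}\label{eq-vf}
\langle v,\nabla f\rangle=f\ell(|f|)+O(|f|).
\end{equation}

Fix $p\in\R^n$ near $0$. We claim that for each $j\le n$ there is a
stratified $\xi_j$ with
$$\Lip\xi_j\le C\ell(\rho),\qquad
|v(p)-\xi_j(p)|\le C\ell(\rho)\max(r_j(p),\rho).$$
Take $\xi_0=0$. If $r_{j-1}(p)\le2\max(r_j(p),\rho)$, take $\xi_j=\xi_{j-1}$.
Otherwise $b=b_j(p)$ satisfies $r_{j-1}(b)\ge r_{j-1}(p)/2$, and the vector
$e=v(b)-\xi_{j-1}(b)\in T_b$ has length at most $C\ell(\rho)r_{j-1}(b)$. We
add to $\xi_{j-1}$ the field that Theorem \ref{thm-strat} gives for $e$. Then
$\xi_j(b)=v(b)$, and the claim follows from item 1 of Proposition
\ref{prop-field}.

Since $r_n(p)=0$, the field $\xi^p=\xi_n$ satisfies
$|v-\xi^p|\le C\rho\ell(\rho)$ on $B_\rho(p)$. Choose a partition of unity
$\{\chi_i\}$ in $\R^n$, with $|\nabla\chi_i|\le C/\rho$, subordinate to balls
$B_\rho(p_i)$ of bounded overlap. Put $\xi=\sum\chi_i\xi^{p_i}$. On overlaps
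the fields $\xi^{p_i}$ differ by $O(\rho\ell(\rho))$, so
$\Lip\xi\le C\ell(\rho)$. Moreover $|v-\xi|\le C\rho\ell(\rho)$, and
$|\langle\xi,\nabla f\rangle|\le C\ell(\rho)|f|$ by (\ref{eq-xif}).

Let $v_{\rho,\tau}$ be the mollification of $v-\xi$ on $\R^n$ at scale
$\tau$. On balls of radius $\tau$ the field $v-\xi$ oscillates by at most
$C\tau\ell(\tau)$. This gives the bounds on the derivatives and, with
(\ref{eq-vf}), the estimate (\ref{eq-v2}). The last inequality in
(\ref{eq-v1}) comes from item 2 of Proposition \ref{prop-field}, which is
preserved by mollification.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ld}]
After a linear change of coordinates and the addition of a constant,
$G(0)=\Id$ and $V(0)=0$. Hamilton's equations give
$$\dot x=p+O(|x||p|),\qquad \dot p=-\nabla V+O(|p|^2).$$
Consider a motion of energy $-E<0$ in a small ball $U$. Along it $V\le-E$ and
$|p|^2\le4|V|$. Apply Proposition \ref{prop-virial} to $f=V$, with
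$\rho=\rho_0$ and $\tau=V(x(t))^2$, and let
$J(t)=\langle v_{\rho,\tau}(x),p\rangle$. Since $|\dot\tau|\le C|V||p|$, we
get
\begin{align*}
\dot J&=\langle Dv\,\dot x,p\rangle+\dot\tau\langle\partial_\tau v,p\rangle
-\langle v,\nabla V\rangle+O(|p|^2)\\
&\ge|V|\bigl((1-C|x|)\,\ell(|V|)-C\bigr).
\end{align*}
If $U$ is small enough, independently of $E$, then $\dot J\ge|V|\ge E$. But
$J$ is bounded while $x\in U$, so the motion leaves $U$. If $0$ is not a
local minimum, there are points arbitrarily close to $0$ where $V<0$. The
motions starting from rest at these points leave $U$.
\end{proof}

\section{Uniqueness of a limit cylinder}

Let $M$ be as in Theorem \ref{thm-ricci}. If $M$ has more than one end, it is
a cylinder by the splitting theorem and there is nothing to prove. From now
on $M$ has one end.

\subsection{The construction of a gauge}

\begin{lemma}\label{lem-position}
Every closed connected two-sided hypersurface $\Sigma\subset M$ bounds a
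compact domain. If $\Sigma$ has constant mean curvature $H$ with respect to
the outer normal, then $H\ge0$.

Suppose that $q_i\to\infty$ and that $(M,q_i)$ converges smoothly to a
cylinder $\R\times N'$ with $N'$ closed. Then the domains $\Omega_i$ bounded
by the images of $\{0\}\times N'$ eventually contain any given compact set,
and $\vol(N')=\vol(N,\bar g)$.
\end{lemma}

\begin{proof}
If $\Sigma$ did not separate $M$, the associated infinite cyclic cover would
have more than two ends, contrary to the splitting theorem. As $M$ has one
end, exactly one side of $\Sigma$ is bounded. The other side contains a ray
that minimizes the distance to $\Sigma$. If $H<0$, the Riccati equation would
produce a focal point on this ray.

Let $b$ be a Busemann function, with the sign for which $\Delta b$ is a
nonnegative measure. Testing with $(1-\dist(o,\cdot)/R)_+$ and using the
volume growth, we see that its total mass $\Delta b(M)$ is finite. From every
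point there is a ray along which $b$ increases with unit speed. Orient $t$
outward. Rays starting at bounded distance from $q_i$ subconverge to rays in
$\R\times N'$, which are vertical. They point outward, because a ray that
went far inward would have to come back through a cross section of bounded
diameter. So every limit $b_\infty$ of $b-b(q_i)$ has $\partial_tb_\infty=1$.

Let $\chi_i$ equal $1$ on $\Omega_i$, equal $1-t$ on the image of
$[0,1]\times N'$, and vanish elsewhere. Then
$$\int\chi_i\,\Delta b=-\int\langle\nabla\chi_i,\nabla b\rangle
\longrightarrow\vol(N').$$
Take any $R$ so large that $\Delta b(M\setminus B_R(o))<\vol(N')$. For large
$i$ the function $\chi_i$ is identically $0$ or $1$ on $B_R(o)$, and the
limit above excludes $0$. So $B_R(o)\subset\Omega_i$. It follows that
$\vol(N')=\Delta b(M)$, and the same holds for $N$.
\end{proof}

\begin{definition}
A {\bf $\delta$-tube} is an embedding $I\times N\to M$, with $I$ an interval,
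such that the metric takes the form $\phi^2dt^2+g_t$, the vector $\partial_t$
points outward, $\av\phi=1$ on each leaf $\Sigma_t=\{t\}\times N$, each leaf
has constant mean curvature $H(t)$, and
$$\|g_t-\bar g\|_{C^6}<\delta,\qquad\|A(t)\|_{C^6}<\delta.$$
Here $A$ is the second fundamental form of the leaves.
\end{definition}

Suppose that $(M,q_i)$ converges smoothly to $\R\times N'$. For graphs
$t=\varphi(y)$, consider the map
$\varphi\mapsto(H(\varphi)-\av H(\varphi),\av\varphi)$. On the exact cylinder
its linearization at a constant is $(-\Delta,\av)$, which is invertible. The
implicit function theorem therefore gives the following.

\medskip\noindent$(*)$ {\it For every $L$ and all large $i$, a neighborhood
of the image of $[-L,L]\times N'$ is foliated by hypersurfaces of constant
mean curvature. They converge smoothly to the slices, and every hypersurface
of constant mean curvature close to one of these slices is a leaf.}
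\medskip

We identify the leaves by flowing along their normals, and we choose $t$ so
that $\av\phi=1$. For the sequence $p_i$ this gives $\delta_i$-tubes over
$[-L_i,L_i]$, with $\delta_i\to0$ and $L_i\to\infty$.

On a tube the Gauss, Codazzi and Riccati equations, with $\ric(g)=0$, read
\begin{gather}
\partial_tg_t=2\phi A,\qquad
\partial_tA=-\nabla^2\phi+\phi\,(\ric(g_t)+2A^2-HA),\label{eq-evol}\\
\scal(g_t)=H^2-|A|^2,\qquad \dv A=0,\qquad
\Delta\phi+|A|^2\phi=-H'.\label{eq-constr}
\end{gather}
We always take $\delta$ small, and the constants $C$ do not depend on
$\delta$ or on the tube. The last equation gives $\phi=1+O(\delta^2)$.
Averaging it, and writing $\|A\|^2=\av|A|^2$, we get
\begin{equation}\label{eq-H}
\tfrac12\|A\|^2\le-H'\le2\|A\|^2,\qquad 0\le H\le\sqrt n\,\|A\|,
\end{equation}
where $H\ge0$ by Lemma \ref{lem-position}.

Let $S$ be the space of symmetric $2$-tensors on $N$ that are divergence free
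for $\bar g$, with the inner product $\av\langle\cdot,\cdot\rangle_{\bar g}$.
Split it orthogonally as $S=E\oplus E'$, where the finite dimensional space
$E$ is spanned by the eigentensors of $\Delta_L$ with nonnegative eigenvalue.
Let $\pi$ and $\pi'$ be the orthogonal projections from all symmetric tensors
onto $E$ and $E'$. Choose $\mu>0$ with $\Delta_L\le-\mu^2$ on $E'$, and put
$$\beta(t)^2=\int_Ie^{-\mu|t-s|}\|A(s)\|^2\,ds.$$
Then $\beta\le C\delta$ and $\beta(s)^2\le e^{\mu|t-s|}\beta(t)^2$. If
$A\equiv0$ the estimates below are trivial, so we assume $\beta>0$.

\begin{lemma}\label{lem-linear}
At times $t$ with $[t-1,t+1]\subset I$, the tensor $A$ and all its
derivatives in space and time are $O(\beta)$, the function $\phi-1$ and all
its derivatives are $O(\beta^2)$, and
\begin{equation}\label{eq-almost}
\partial_tA=\ric(g_t)+O(\beta^2),\qquad
\partial_t^2A+\Delta_L^{g_t}A=O(\beta^2).
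\end{equation}
Here derivatives and norms are those of $g_t$, and the errors in
(\ref{eq-almost}) are bounded in every $C^k$.
\end{lemma}

\begin{proof}
The tube is Ricci flat and noncollapsed, and by the Gauss and Codazzi
equations its curvature is bounded. Its leaves have constant mean curvature
and bounded second fundamental form. By elliptic regularity, all derivatives
of the curvature, of $A$ and of $\phi$ are bounded away from the ends of $I$.

Divide the second equation in (\ref{eq-evol}) by $\phi$ and differentiate it
in $t$. Since $\dv A=0$ and $dH=0$ on the leaves, the formula for the
variation of the Ricci tensor gives
\begin{align*}
(\phi^{-1}\partial_t)^2A+\Delta_LA={}&\nabla\phi*\nabla A+\nabla^2\phi*A
+A*\partial_tA+A*A*A\\
&-\phi^{-1}\partial_t(\phi^{-1}\nabla^2\phi).
\end{align*}
Next differentiate $\Delta\phi=\av(|A|^2\phi)-|A|^2\phi$ in $t$ and apply
elliptic estimates on the leaves. On any interior slab $I'\times N$ this
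bounds the $W^{k+1,2}$ norms of $\phi-1$ and $\nabla^2\phi$ by
$C\|A\|_{W^{k+1,2}}$. So the right hand side above has $W^{k,2}$ norm at most
$C\|A\|_{W^{k+1,2}}$ on the same slab. The left hand side is elliptic on
$I\times N$. Interior estimates and interpolation bound every derivative of
$A$ at time $t$ by $C\|A\|_{L^2([t-1,t+1]\times N)}\le C\beta(t)$. The
equation for $\phi$ is quadratic in $A$, and the remaining claims follow.
\end{proof}

\subsection{The case without integrability}

We first dispose of the growing and the decaying modes. What remains is
Newton's equation on $E$, up to small errors.

\begin{lemma}\label{lem-reduce}
There is a real analytic function $f$ near $0\in E$, with $f(0)=0$ and
depending only on $\bar g$, such that the following holds. For every
$\epsilon>0$ there are $\delta>0$ and $L\ge1$ such that every $\delta$-tube
determines smooth curves $x(t),p(t)$ in $E$ which, whenever
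$[t-L,t+L]\subset I$, satisfy $|x|\le C\delta$, $|p|\le C\beta$ and
\begin{equation}\label{eq-newton}
|\dot x-2p|\le\epsilon\beta,\qquad |\dot p+\nabla f(x)|\le C\beta^2,\qquad
\bigl|f(x)+\|A\|^2-H^2\bigr|\le\epsilon\beta^2.
\end{equation}
The constant $C$ does not depend on $\epsilon$.
\end{lemma}

\begin{proof}
By the slice theorem (\cite{ebin}; compare \cite{ct,sesum}) there are
diffeomorphisms $\psi_t$ close to the identity with
$\dv_{\psi_t^*\bar g}g_t=0$. They are given by the implicit function theorem,
modulo Killing fields, so $\psi_t\in C^{6,1/2}$ is a smooth function of
$g_t\in C^{5,1/2}$. Let a tilde denote the push forward by $\psi_t$. Then
$\tilde g-\bar g\in S$ and $\|\tilde g-\bar g\|_{C^5}\le C\delta$. By Lemma
\ref{lem-linear},
\begin{equation}\label{eq-slice}
\partial_t\tilde g=2\tilde\phi\tilde A+\mathcal L_X\tilde g,\qquad
\|X\|_{C^2}\le C\beta,\qquad
\partial_t\tilde A=\ric(\tilde g)+O(\beta^2).
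\end{equation}
The scalar curvature is $O(\beta^2)$ by (\ref{eq-constr}). So the first
eigenfunction of $-4\Delta+\scal$ is constant up to $O(\beta^2)$ in
$C^{2,1/2}$, and with (\ref{eq-dlambda}) we get
\begin{equation}\label{eq-lam}
\lambda(\tilde g)=H^2-\|A\|^2+O(\beta^4),\qquad
d\lambda_{\tilde g}(k)=-\av\langle\ric(\tilde g)+O(\beta^2),k\rangle_{\tilde g}.
\end{equation}

Let $\nabla\lambda$ be the gradient for the fixed inner product defined by
$\bar g$. The linearization of $\pi'\nabla\lambda$ at $\bar g$ is invertible
on $E'$. Hence there is an analytic map
$\gamma(x)=\bar g+x+\Phi(x)$, defined near $0\in E$, with $\Phi(x)\in E'$,
$\Phi(x)=O(|x|^2)$ and $\pi'\nabla\lambda(\gamma(x))=0$. Put
$f=\lambda\circ\gamma$, and write
$$\tilde g=\gamma(x)+y,\qquad x=\pi(\tilde g-\bar g),\quad y\in E'.$$
The same invertibility, (\ref{eq-lam}) and $\ric(\tilde g)=O(\beta)$ give
\begin{equation}\label{eq-y}
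\|y\|_{C^{2,1/2}}\le C\|\pi'\nabla\lambda(\tilde g)\|_{C^{0,1/2}}
\le C\|\pi'\ric(\tilde g)\|_{C^{0,1/2}}+C\delta\beta.
\end{equation}

We claim that $\|y\|_{C^{2,1/2}}/\beta$ is as small as we like if $\delta$ is
small and $L$ is large. Take any sequence of $\delta_i$-tubes containing
$[-L_i,L_i]$, with $\delta_i\to0$ and $L_i\to\infty$. By Lemma
\ref{lem-linear}, a subsequence of $A/\beta(0)$ converges in
$C^3_{\rm loc}(\R\times N)$ to a tensor $a$ with
$$\partial_t^2a+\Delta_L^{\bar g}a=0,\qquad
\int_\R e^{-\mu|t|}\|a(t)\|^2\,dt\le1.$$
The component of $a$ along an eigentensor in $E'$ is
$c_+e^{\nu t}+c_-e^{-\nu t}$ with $\nu\ge\mu$. The integral bound forces
$c_+=c_-=0$, so $\pi'a=0$. By (\ref{eq-almost}), and since $\psi_0$ tends to
the identity, $\pi'\ric(\tilde g)/\beta$ at $t=0$ tends to
$\pi'\partial_ta(0)=0$ in $C^{0,1/2}$. The claim follows from (\ref{eq-y}).

The derivative of $\lambda(\gamma(x)+y)$ in $y\in E'$ vanishes at $y=0$, for
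every $x$. Therefore
\begin{equation}\label{eq-taylor}
\lambda(\tilde g)=f(x)+O(\|y\|^2),\qquad
d\lambda_{\tilde g}\circ D\gamma_x=df_x+O(\|y\|^2).
\end{equation}
The first identity and (\ref{eq-lam}) give the last estimate in
(\ref{eq-newton}).

Define $p\in E$ by
$\langle p,e\rangle=\av\langle\tilde A,D\gamma_x(e)\rangle_{\tilde g}$ for
$e\in E$. Then $p=\pi\tilde A+O(\delta\beta)$. Since $\mathcal L_X\bar g$ is
orthogonal to $S$, (\ref{eq-slice}) gives
$\dot x=2\pi\tilde A+O(\delta\beta)$, and the first estimate follows. Finally
$\partial_t\tilde g$ and $\dot x$ are $O(\beta)$, so
$$\langle\dot p,e\rangle
=\av\langle\ric(\tilde g),D\gamma_x(e)\rangle_{\tilde g}+O(\beta^2)|e|
=-df_x(e)+O(\beta^2)|e|,$$
by (\ref{eq-slice}), (\ref{eq-lam}) and (\ref{eq-taylor}).
\end{proof}

Let $t_+\le\infty$ be the right endpoint of $I$, let $H(t_+)\ge0$ be the
limit of $H$ there, and define
$$h(t)=H(t_+)+\int_t^{t_+}\beta^2\,ds.$$
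By Fubini's theorem and (\ref{eq-H}), whenever $[t-1,t+1]\subset I$ we have
$H\le Ch$ and $h\le C(H+\beta^2)$. Also $H\le C\beta$, and $\beta$ changes by
a bounded factor in unit time. Hence at such times
\begin{equation}\label{eq-h}
H\le Ch,\qquad\beta^2\le Ch,\qquad h\le C\beta\le C\delta.
\end{equation}
The next proposition takes the place of the integrability assumption.

\begin{proposition}\label{prop-main}
There are $\delta,\eta>0$ and $L,C$, depending only on $\bar g$, such that on
every $\delta$-tube, and for all $t_1<t_2$ with $[t_1-L,t_2+L]\subset I$,
\begin{equation}\label{eq-main}
h(t_1)-h(t_2)\le Ch(t_1)\int_{t_1}^{t_2}H\,dt
+Ch(t_1)^\eta\bigl(\beta(t_1)+\beta(t_2)\bigr),
\end{equation}
and
\begin{equation}\label{eq-length}
\int_{t_1}^{t_2}\beta\,dt\le
C\log\frac{\vol(\Sigma_{t_2})}{\vol(\Sigma_{t_1})}+Ch(t_1)^{\eta/2}.
\end{equation}
\end{proposition}

\begin{proof}
We will choose $\eta,\epsilon\in(0,1/4)$ first, and then $\delta$ and $L$.
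Let $\Lambda(t)=\ell(h(t))$. By (\ref{eq-h}), $\Lambda$ is large and
$0\le\Lambda'=\beta^2/h\le C$. Apply Proposition \ref{prop-virial} to the
function $f$ of Lemma \ref{lem-reduce}, with
$$\rho=h(t_1)^\eta,\qquad\tau=h(t)^3,$$
and put $J(t)=\langle v_{\rho,\tau}(x),p\rangle$ for $t\in[t_1,t_2]$. Then
$\ell(\rho)\le\eta\Lambda$, $\ell(\tau)=3\Lambda$, and
\begin{equation}\label{eq-J}
|J|\le C\Lambda(t_1)h(t_1)^\eta\beta.
\end{equation}
For small $\delta$, (\ref{eq-h}) gives $\tau\le\epsilon\beta^2$ and
$|\dot\tau|\le\epsilon\beta$. Also $|f(x)|\le C\beta^2$. From (\ref{eq-v1}),
(\ref{eq-v2}) and (\ref{eq-newton}) we obtain
\begin{align*}
\dot J&=2\langle Dv\,p,p\rangle+\langle Dv(\dot x-2p),p\rangle
+\dot\tau\langle\partial_\tau v,p\rangle+\langle v,\dot p\rangle\\
&\ge-f\ell(|f|)-C(\eta+\epsilon)\Lambda\beta^2.
\end{align*}

Put $q=H^2+\epsilon\beta^2$, so that $f\le q-\|A\|^2$ and $q\ge h^3$. If
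$f<0$, then $|f|\le Ch$ implies $\ell(|f|)\ge\Lambda/2$, and so
$-f\ell(|f|)\ge\frac12\Lambda(\|A\|^2-q)$. If $f\ge0$, then $\|A\|^2\le q$
and $f\ell(f)\le q\ell(q)\le3\Lambda q$. In both cases
\begin{equation}\label{eq-Jdot}
\dot J\ge\Lambda\Bigl(\tfrac12\|A\|^2-4H^2-C(\eta+\epsilon)\beta^2\Bigr).
\end{equation}
Since $\Lambda\ge1$ and $|\Lambda'|\le C$, Fubini's theorem gives
$$\int_{t_1}^{t_2}\Lambda\beta^2\le C\int_{t_1}^{t_2}\Lambda\|A\|^2
+C\sum_{i=1,2}\Lambda(t_i)\beta(t_i)^2,$$
and $\Lambda\beta^2\le C\ell(h)h^{1/2}\beta\le Ch(t_1)^\eta\beta$. We now
integrate (\ref{eq-Jdot}), and fix $\eta$ and $\epsilon$ so small that its
last term can be absorbed. With (\ref{eq-J}) this yields
$$\int_{t_1}^{t_2}\Lambda\beta^2\le C\int_{t_1}^{t_2}\Lambda H^2
+C\Lambda(t_1)h(t_1)^\eta\bigl(\beta(t_1)+\beta(t_2)\bigr).$$
The left side is at least $\Lambda(t_1)(h(t_1)-h(t_2))$. On the right,
$\Lambda H\le Ch\ell(h)\le Ch(t_1)\Lambda(t_1)$. Dividing by $\Lambda(t_1)$
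gives (\ref{eq-main}).

To prove (\ref{eq-length}), let $I'\subset[t_1,t_2]$ be a closed interval on
which $\theta\le h\le2\theta$. On $I'$ we have
$\theta/C\le\beta\le C\theta^{1/2}$. For a number $s$ in this range let
$I'_s=\{t\in I':s\le\beta\le2s\}$. If this set is not empty, we apply
(\ref{eq-main}) between its first and last points and get
$$\int_{I'_s}\beta\le\frac1s\int_{I'_s}\beta^2
\le C\frac{\theta}{s}\int_{I'}H+C\theta^\eta.$$
Summing over dyadic $s$ gives
$\int_{I'}\beta\le C\int_{I'}H+C\theta^\eta\ell(\theta)$. Now sum over dyadic
$\theta\le h(t_1)$, and use $\frac{d}{dt}\log\vol(\Sigma_t)=\av(\phi H)=H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ricci}]
Let $\delta$ and $L$ be as in Proposition \ref{prop-main}. Extend the tube
around $p_i$ given by $(*)$ to a maximal $\delta/2$-tube over $[-L_i,T_i)$.
We show that $T_i=\infty$ for some $i$. Suppose that all $T_i$ are finite.

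By (\ref{eq-H}), on the $i$-th tube
$$\beta^2\le\int\|A\|^2\,dt\le2H(-L_i)\longrightarrow0.$$
By Lemma \ref{lem-linear}, $A\to0$ with all derivatives, uniformly on
$[-L_i+1,T_i-2]$. Choose $q_i\in\Sigma_{T_i-2}$. These points lie outside the
domains bounded by the leaves $\Sigma_0$, so $q_i\to\infty$ by Lemma
\ref{lem-position}.

Pass to a pointed Gromov--Hausdorff limit $M_\infty$ of $(M,q_i)$. The limit
of the leaves $\Sigma_{T_i-2}$ is compact and separates $M_\infty$ into two
unbounded parts. One of them is a half cylinder over $(N,g')$, where $g'$ is
a subsequential limit of $g_{T_i-2}$. By the splitting theorem,
$M_\infty=\R\times Y$ with $Y$ compact. Translations move every ball into the
half cylinder, so $M_\infty$ is the smooth cylinder $\R\times(N,g')$, and the
convergence is smooth. The leaves $\Sigma_{T_i-2}$ converge to a closed
totally geodesic hypersurface, which is a slice by the maximum principle.

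By $(*)$, for large $i$ the foliation continues up to time $T_i+L+1$, with
$A\to0$ smoothly on the new part. The new leaves lie outside the old ones, so
we obtain a $\delta$-tube. By Lemma \ref{lem-position}, both
$\vol(\Sigma_0)$ and $\vol(\Sigma_{T_i+1})$ tend to $\vol(N,\bar g)$.
Moreover $h(0)\le C\beta(0)\to0$. Now (\ref{eq-length}) gives
$$\int_0^{T_i+1}\|\partial_tg_t\|_{C^6}\,dt
\le C\int_0^{T_i+1}\beta\,dt\longrightarrow0.$$
So for large $i$ we have a $\delta/2$-tube up to time $T_i+1$, which
contradicts maximality.

We thus have a $\delta$-tube with $t_+=\infty$. Its part over $[0,\infty)$ is
complete, so it is the whole unbounded side of $\Sigma_0$. The volumes of the
leaves are bounded, so $\int^\infty H\,dt<\infty$. Consequently $H$, $h$ and
$\beta$ tend to zero. Let $t_2\to\infty$ in (\ref{eq-main}). For large $t_1$
the first term on the right can be absorbed, and we get
$$h^{1-\eta}\le C\beta.$$
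Since $h'=-\beta^2$, it follows that
$$h(t)\le Ct^{-1/(1-2\eta)},\qquad
\int_t^\infty\beta\,ds\le C\int_t^\infty h^{\eta-1}(-h')\,ds\le Ch(t)^\eta.$$
By Lemma \ref{lem-linear}, every covariant derivative of $\partial_tg_t$ is
$O(\beta)$. Gronwall's inequality and induction on $k$ show that $g_t$ is
bounded in each $C^k$. Hence $g_t$ converges to a metric $g_\infty$, and all
derivatives of $g-dt^2-g_\infty$ are $O(t^{-\kappa})$ with
$\kappa=\eta/(1-2\eta)$.

Finally, $(M,p_i)$ converges both to $\R\times(N,\bar g)$ and to
$\R\times(N,g_\infty)$. An isometry between these cylinders takes lines to
lines, and therefore slices to slices. So $g_\infty=\bar g$ after a
diffeomorphism of $N$, and Theorem \ref{thm-ricci} is proved.
\end{proof}

\end{document}
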